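\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corollaryx}[thmx]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\T{\mathbb{T}}\def\BB{\mathbb{B}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}\def\cO{\mathcal{O}}\def\cR{\mathcal{R}}\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}\def\cW{\mathcal{W}}
\def\fa{\mathfrak{a}}\def\fg{\mathfrak{g}}\def\fn{\mathfrak{n}}\def\fv{\mathfrak{v}}
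\def\rD{\mathrm{D}}\def\rSD{\mathrm{SD}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\EL}{EL}\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\colim}{colim}

\title{Every order of dilation occurs in dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zhou showed that every $k\ge 0$ is the order of dilation of a Milnor fiber of dimension $2k+2$, and conjectured that no Liouville domain of smaller dimension has order of dilation or semi-dilation equal to $k$. We prove that every $k$ is the order of dilation and of semi-dilation of a Weinstein domain in each dimension $2n\ge 8$. For $k\ge 4$ the domain can be chosen diffeomorphic to a ball. The conjecture therefore fails in all of these dimensions, and no bound in terms of the dimension can replace it.
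\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

The circle action on symplectic cochains is a source of obstructions to exact embeddings of Liouville domains. Seidel and Solomon \cite{SS} called a class a dilation if the BV operator sends it to the unit. Weaker conditions of the same kind are the higher dilations of Zhao \cite{Zhao} and the cyclic dilations of Li \cite{Li}; see \cite{FL} for their relation to symplectic capacities. Zhou \cite{Z} made these conditions quantitative. A Liouville domain $W$ admits a \emph{$k$-dilation} if the unit is exact in the truncation $SC^*(W)\otimes\langle 1,u^{-1},\ldots,u^{-k}\rangle$ of the $S^1$-equivariant complex. It admits a \emph{$k$-semi-dilation} if this holds after correcting the unit by other classes of constant loops. The least such $k$ are the \emph{order of dilation} $\rD(W)$ and the \emph{order of semi-dilation} $\rSD(W)$, with value $\infty$ if there is none. One has $\rSD\le\rD$, and neither number increases on passing to an exact subdomain. Coefficients are rational throughout, unless indicated otherwise.

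\subsection{Orders of dilation in a fixed dimension}
Theorem A of \cite{Z}, in the precise form \cite[Theorem 5.4]{Z}, states that for $n\ge k+1$ the Milnor fiber of $x_0^{k+1}+\cdots+x_n^{k+1}$ has $\rD=\rSD=k$. So the values $0,\ldots,n-1$ occur in dimension $2n$. Zhou conjectured that there are no other finite values \cite[Conjecture 5.12]{Z}: on a Liouville domain of dimension $2n$, each of $\rD$ and $\rSD$ should be infinite or smaller than $n$. The standard ways of producing new $k$-dilations from old ones, by subdomains, products, Lefschetz fibrations and flexible handles, do not raise $k$. We know of no earlier domain whose order is finite and at least $n$.

Our main result removes the dependence of the dimension on $k$.

\begin{thmx}\label{thm:A}
For every $n\ge 4$ and every $k\ge 0$ there is a simply connected Weinstein domain $W$ of dimension $2n$ with $c_1(W)=0$ and
$$\rD(W)=\rSD(W)=k.$$
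If $k\ge 4$, then $W$ can be chosen diffeomorphic to the ball.
\end{thmx}

The cases $k\le n-1$ of the first assertion are Zhou's. The cases $k\ge n$ disprove his conjecture, for both invariants, in every dimension $2n\ge 8$. No assumption on the topology of the domain restores a bound.

\begin{corollaryx}\label{cor:B}
Let $k\ge 4$. Every Weinstein domain of dimension at least $8$ is almost symplectomorphic to a Weinstein domain with $\rD=\rSD=k$.
\end{corollaryx}

The hierarchy of embedding obstructions given by $\rD$ is thus infinite on a single smooth manifold.

\begin{corollaryx}\label{cor:C}
For $n\ge 4$ there is a sequence of Weinstein subdomains $W_4\subset W_5\subset\cdots$, each diffeomorphic to the $2n$-ball, with $\rD(W_k)=\rSD(W_k)=k$. In particular $W_k$ is not an exact subdomain of $W_j$ when $j<k$.
\end{corollaryx}

\begin{remark}
We do not settle the conjecture in dimensions $4$ and $6$. Our construction prescribes the fundamental groups of the smooth pieces of a Lagrangian skeleton, and this requires $n\ge 4$.
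\end{remark}

\subsection{The construction}
The skeleton of our eight-dimensional domain is a foam, that is, a union of $4$-manifolds glued along $3$-manifolds. Through the open-closed map, the unit becomes the fundamental class of the foam in the Hochschild homology of the wrapped Fukaya category. We arrange that this class is, up to $u^2$-torsion, a sum of fundamental classes of $4$-tori.

The integer $k$ enters as the exact $u$-divisibility of the Chern character of a class in $K_{-3}(R)$, where $R$ is a dg algebra with generators in degrees $0$ and $1$ only. By Goodwillie's theorem, this divisibility is unbounded. On the other hand, generators and relations can be encoded in the fundamental groups of $3$- and $4$-manifolds, whatever the value of $k$. Divisibility by $u^k$ then gives the lower bound for $\rD$, and non-divisibility by $u^{k+1}$ gives the upper bound.

\begin{remark}
Several ideas are borrowed. Foams with flat connections were related to algebraic $K$-theory by Gepner, Im, Khovanov and Kitchloo \cite{GIKK}. The duality behind the lower bound was suggested by Efimov's work on non-degeneration of the Hodge-to-de Rham spectral sequence and on rigidity of localizing motives \cite{E1,E2}, although we use no result from it. Lemma \ref{lem:kernel} presents a category as a localization of a directed one, a device of Abouzaid and Seidel, see \cite{GPS1}. Proposition \ref{prop:3mfd} is an equivariant variant of realization theorems of Sullivan \cite{Su} and Turaev \cite{Tu}, with a surgery argument as in \cite{CL}. The use of $X\oplus X[1]$ to change the middle cohomology of a Weinstein domain is in the spirit of Lazarev \cite{La}.
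\end{remark}

\subsection*{Organization of the paper}
The algebraic data depending on $k$ are constructed in \S\ref{s2}. In \S\ref{s3} we attach a Weinstein domain to a foam and give a formula for its unit. In \S\ref{s4} we encode ring relations in groups. The examples are assembled in \S\ref{s5}, where Theorem \ref{thm:A} and its corollaries are proved.

\section{Algebraic preliminaries}\label{s2}

\subsection{Cyclic homology}
We work with small dg categories over $\Q$ and use homological gradings. Tensor products, functor categories and colimits are derived. The letter $\cC$ always denotes an idempotent complete pretriangulated category, and tensor products of such categories are completed accordingly.

Let $C(\cA)$ be the Hochschild mixed complex of $\cA$, and let $u$ have degree $-2$. We write $HC^-$, $HP$, $HC$ and $H^{(k)}$ for the homology of
$$C[[u]],\qquad C((u)),\qquad C((u))/uC[[u]],\qquad C[u]/u^k$$
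with the equivariant differential. We use the following facts.

\begin{enumerate}
\item[(C1)] The functor $C$ is Morita invariant, preserves filtered colimits and tensor products, and takes localization sequences to exact triangles \cite{Ke}. The Chern character $\ch:K_j\to HC^-_j$, defined on nonconnective $K$-theory, respects products and connecting maps \cite{CT}.
\item[(C2)] If a map of connective dg algebras is surjective with nilpotent kernel on $H_0$, then it induces an isomorphism on $HP$ \cite[II.5.1, IV.2.1]{Go}.
\item[(C3)] If $A$ is connective, then $K_j(A)\cong K_j(H_0A)$ for $j\le 1$; see \cite{Wa} and, for negative $j$, \cite[Theorem 9.53]{BGT}.
\end{enumerate}

The exact sequence $HC_{j-1}\to HC^-_j\to HP_j\to HC_{j-2}$ shows that
\begin{equation}\label{eq:conn}
HC^-_j=HP_j\quad\text{for $j\le 0$, if the mixed complex is connective.}
\end{equation}
Let $\alpha\in HC^-_j(\cA)$, and let $p\ge j$ have the parity of $j$. We denote by $\alpha_{[p]}\in HC_p(\cA)$ the image of $u^{(j-p)/2}\alpha\in HP_p(\cA)$. A linear functional $\phi$ on $HC_p(\cA)$ is the same as a morphism $C(\cA)\to\Q[p]$ in the derived category of mixed complexes. It induces maps $\phi_*:HC^-_*(\cC\otimes\cA)\to HC^-_{*-p}(\cC)$, natural in $\cC$, and
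\begin{equation}\label{eq:phi}
\phi_*(\gamma\cdot\alpha)=\pm\phi(\alpha_{[p]})\,u^{(p-j)/2}\gamma .
\end{equation}

For $X\in\cC$, let $\End_{\ge0}(X)$ be the connective cover of the endomorphism dg algebra, and let $\End_0(X)$ be its $H_0$. By (C2) and \eqref{eq:conn}, a homomorphism of ordinary algebras $f:A\to\End_0(X)$ defines a map
$$f_!:HP_0(A)\to HP_0(\End_0X)\cong HC^-_0(\End_{\ge0}X)\to HC^-_0(\cC).$$
This map is natural in $\cC$ and additive under direct sums of pairs $(X,f)$. If $f$ comes from a dg functor $\Perf A\to\cC$, then $f_!$ is the map induced by that functor.

Let $\Fil_m\cC$ be the category of diagrams $F=(0=F_0\to F_1\to\cdots\to F_m)$. We call $\gr_iF=\Cone(F_{i-1}\to F_i)$ the graded pieces of $F$, and $F_m$ its total object.

\begin{lemma}\label{lem:nil}
The kernel of $\End_0(F)\to\prod_i\End_0(\gr_iF)$ has vanishing $m$-th power.
\end{lemma}
\begin{proof}
Write $F$ as a one-sided twisted complex on $\bigoplus_i\gr_iF$. Its endomorphisms are triangular $m\times m$ matrices, and a class in the kernel has a strictly triangular representative.
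\end{proof}

For a space $X$ put $\Q[X]=\colim_X\Q$. A functor $\Q[X]\to\cC$ is a local system on $X$ with values in $\cC$. If $X$ is connected, then $\Q[X]$ is the algebra $C_*(\Omega X)$. There is a natural \emph{assembly map} $C_*(X)=\colim_XC(\Q)\to C(\Q[X])$, where the source has the trivial circle action. Put
$$\Lambda=\Q[\T^4]=\Q[x_1^{\pm1},\ldots,x_4^{\pm1}],\qquad \omega=\ch\{x_1,x_2,x_3,x_4\}\in HC^-_4(\Lambda).$$
Then $\omega$ is the image of $[\T^4]$ under assembly. When $C(\Lambda)$ is identified with the de Rham complex, $\omega$ is the logarithmic volume form, which spans a direct summand. Hence
\begin{equation}\label{eq:omega}
u^{k-1}\omega\neq0\quad\text{in }H^{(k)}(\Lambda)\text{ for every }k\ge1 .
\end{equation}

\subsection{A Chern character with prescribed divisibility}
Let $\cO=\{f\in\Q[t]\mid f(0)=f(1)\}$ be the coordinate ring of the nodal cubic. Let $\theta\in K_{-1}(\cO)$ be the image of $(1,0)\in K_0(\Q\times\Q)$ under the connecting map of the Milnor square defining $\cO$. Let $\mathsf A=\Q\langle p,q\rangle/(pq-qp-1)$ be the Weyl algebra. For $\nu\ge0$ put
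$$S_\nu=\cO^{\otimes4}\otimes\Q[y^{\pm1}]\otimes\mathsf A^{\otimes\nu},\qquad \beta=\theta\cdot\theta\cdot\theta\cdot\theta\cdot\{y\}\in K_{-3}(S_0).$$
We also write $\beta$ for its image in $K_{-3}(S_\nu)$. Fix a matrix $w\in GL_r(\Lambda\otimes S_0)$ with
$$[w]=\{x_1,x_2,x_3,x_4\}\cdot\beta\in K_1(\Lambda\otimes S_0).$$
We take it of the form $w'\oplus 1$, with two blocks of equal size.

For each $\nu$ choose a finite-dimensional subspace $E\subset S_\nu$ with the following properties. It contains the unit, which we call $z$ when it is viewed as an element of $E$. The entries of $w$ lie in $\Lambda\otimes E$. Finally,
$$S_\nu=T(E)/(z-1,\ \cR),\qquad\text{where }\cR=\ker(E\otimes E\to S_\nu).$$
As $S_\nu$ is finitely presented, we can take the span of all monomials of length at most $d$ in a finite generating set, for $d$ large.

Let $R_\nu$ be the dg algebra freely generated by two copies $E',E''$ of $E$ in degree $0$, with $z'=z''=1$, and by a copy of $\cR$ in degree $1$. Its differential is the inclusion $\cR\subset E'\otimes E''$. Since $z\otimes a-a\otimes z\in\cR$ for all $a\in E$, we have $H_0R_\nu=S_\nu$. By (C3) we regard $\beta$ as a class in $K_{-3}(R_\nu)$. Since the generators have degrees $0$ and $1$, every homomorphism $S_\nu\to H_0A$ lifts to a map of dg algebras $R_\nu\to A$.

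\begin{proposition}\label{prop:div}
For every $k\ge4$ there is $\nu$ such that
$$\ch(\beta)\in u^k\,HC^-_{2k-3}(R_\nu),\qquad \ch(\beta)_{[2k-3]}\neq0\ \text{ in }HC_{2k-3}(R_\nu).$$
\end{proposition}
\begin{proof}
Let $k(\nu)$ be the least $k$ for which $\ch(\beta)_{[2k-3]}\ne0$ in $HC_{2k-3}(R_\nu)$.

\textbf{Step 1: $k(0)\le4$.} Consider the cyclic $1$-cocycle $\tau(f,g)=\int_0^1f\,dg$ on $\cO$, and the residue cocycle on $\Q[x^{\pm1}]$. Up to sign, $\{x\}\cdot\theta=[\mathcal L]-1$, where $\mathcal L$ is the line bundle over $\cO[x^{\pm1}]$ whose fibers at $t=0$ and $t=1$ are glued by $x$. The product of the two cocycles is a nonzero multiple of $\int f_0\,df_1\,df_2$, integrated over the torus $\{|x|=1\}\times[0,1]/(0\sim1)$. On this torus $\mathcal L$ has degree $\pm1$, so $\tau(\ch(\theta)_{[1]})\neq0$ by the Chern--Weil formula. The product of four copies of $\tau$ with the residue in $y$ is therefore nonzero on $\ch(\beta)_{[5]}$. Now pull this cocycle back along $R_0\to S_0$.

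\textbf{Step 2: $k(\nu+1)\le k(\nu)+1$.} The Hochschild homology of $\mathsf A$ is $\Q$, placed in degree $2$ \cite{Sr}, and $\Q\to\mathsf A$ induces an isomorphism on $HP$ \cite{Bl}. So $C(\mathsf A)\simeq\Q[2]$, and $\ch[\mathsf A]$ is $u$ times a generator. It follows that $HC_{p+2}(R_\nu\otimes\mathsf A)\cong HC_p(R_\nu)$, with $\ch(\beta)_{[p+2]}$ corresponding to $\ch(\beta)_{[p]}$. The identity of $S_{\nu+1}$ lifts to a map $R_{\nu+1}\to R_\nu\otimes\mathsf A$, which preserves $\beta$ by (C3). This proves the inequality.

\textbf{Step 3: $k(\nu)$ is unbounded.} Lift the inclusions $S_\nu\subset S_{\nu+1}$ to maps $R_\nu\to R_{\nu+1}$, and let $R_\infty$ be the colimit. We have $\colim_\nu C(\mathsf A^{\otimes\nu})\simeq\colim_\nu\Q[2\nu]\simeq0$. So $C(H_0R_\infty)\simeq 0$, and $HP(R_\infty)=0$ by (C2). Thus, for each $p$, the class $\ch(\beta)_{[p]}$ vanishes in $HC_p(R_\infty)=\colim_\nu HC_p(R_\nu)$, and hence in $HC_p(R_\nu)$ for all large $\nu$.

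By these three steps, the first $\nu$ with $k(\nu)\ge k$ has $k(\nu)=k$. Then $\ch(\beta)_{[2k-5]}=0$. The exact sequence $HC^-_{2k-3}\xrightarrow{u}HP_{2k-5}\to HC_{2k-5}$ and \eqref{eq:conn} give the divisibility by $u^k$.
\end{proof}

From now on we fix $k\ge4$ and such a $\nu$, and write $S=S_\nu$ and $R=R_\nu$.

\subsection{Three modules}\label{ss:modules}
Let $B$ be the finite-dimensional algebra, with primitive idempotents $e_0,e_1,e_2$, whose projective left modules $P_i=Be_i$ satisfy
$$\Hom(P_2,P_1)=\Hom(P_1,P_0)=E,\qquad\Hom(P_2,P_0)=E\cdot E\subset S.$$
Composition is multiplication in $S$, and the only other morphisms are scalars. Viewed as a category with three objects, $B$ has a free dg resolution with two copies of $E$ in degree $0$ and a copy of $\cR$ in degree $1$. Inverting the two arrows $z$ in this resolution amounts to contracting them, and the result is $R$. So there is a localization sequence
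\begin{equation}\label{eq:loc}
\cD\to\Perf B\to\Perf R,
\end{equation}
where $\cD$ is the thick subcategory generated by the modules $M_i=P_i/zP_{i+1}$ for $i=0,1$. The sequence stays exact after tensoring with any category.

The matrix $w$ defines a map $(\Lambda\otimes P_2)^r\to(\Lambda\otimes P_1)^r$. Its source is concentrated at the vertex $2$, where the map is $\Lambda^r\to(\Lambda\otimes E)^r$. This is split injective over $\Lambda$: multiply by $w^{-1}$, then apply a linear functional on $S$ that sends $1$ to $1$. The cokernel is free over $\Lambda$, because $w=w'\oplus1$ and the cokernel of $w'$ becomes free on adding $\Lambda^{r/2}$. Define $\Lambda\otimes B$-modules
$$V_1=(\coker w)^{\oplus4},\qquad V_2=\Lambda\otimes M_1^{\oplus4},\qquad V_3=\Lambda\otimes M_0^{\oplus4}.$$
Each $V_b$ is nonzero, and each $e_iV_b$ is free over $\Lambda$ of rank divisible by $4$. Each $V_b$ is the cokernel of a matrix $d_b$ with entries in $\Lambda\otimes E$, which is split injective over $\Lambda$ and invertible over $\Lambda\otimes S$. So the $V_b$ lie in $\Perf\Lambda\otimes\cD$, and they generate it as a thick subcategory.

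\begin{proposition}\label{prop:modules}
\begin{enumerate}
\item The class $\ch(V_1)-r\ch(V_2)\in HC^-_0(\Perf\Lambda\otimes\cD)$ is divisible by $u^k$.
\item There is a functional $\phi$ on $HC_{2k-4}(\cD)$ with $\phi_*\ch(V_1)=u^k\omega$ and $\phi_*\ch(V_2)=\phi_*\ch(V_3)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\partial$ denote the connecting maps of \eqref{eq:loc}. We have $[V_1]-r[V_2]=\pm4\,\partial[w]$, and therefore
\begin{equation}\label{eq:V1V2}
\ch(V_1)-r\ch(V_2)=\pm4\,\omega\cdot\partial\ch(\beta).
\end{equation}
Together with Proposition \ref{prop:div}, this gives (1).

The $P_i$ form a full exceptional collection, so $HC_*(B)=K_0(B)\otimes HC_*(\Q)$. In particular $HC_{2k-3}(B)=0$. Hence $\partial\ch(\beta)_{[2k-3]}$ is a nonzero element of $HC_{2k-4}(\cD)$, and it maps to zero in $HC_{2k-4}(B)$. The two classes $\ch(M_i)_{[2k-4]}$ map to the linearly independent classes $[P_i]-[P_{i+1}]$. So there is a functional $\phi$ that vanishes on these two classes and not on the first one. After rescaling $\phi$, (2) follows from \eqref{eq:V1V2} and \eqref{eq:phi}.
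\end{proof}

Since $B$ is smooth and proper, $\cC\otimes\Perf B$ is the category of representations of $B$ in $\cC$, and
\begin{equation}\label{eq:adj}
\hom(X\otimes P_i,L)\simeq\hom(X,e_iL).
\end{equation}
The next lemma lets us work with actions that are only given up to homotopy.

\begin{lemma}\label{lem:rigid}
\begin{enumerate}
\item Every representation of $B$ in the homotopy category $H_0\cC$ lifts to an object of $\cC\otimes\Perf B$.
\item Let $X\in\cC$ and let $f:\Lambda\to\End_0(X)$ be a homomorphism. Suppose that $L\in\cC\otimes\Perf B$ lifts the representation $X\otimes_\Lambda V_b$. Then $L\in\cC\otimes\cD$, and $\phi_*\ch(L)$ equals $u^{k-2}f_!(u^2\omega)$ if $b=1$, and $0$ if $b=2,3$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), choose cycles representing a basis of the arrows, and null-homotopies for a basis of the relations. This defines a dg functor on the free resolution of $B$.

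For (2), let $\Lambda_X=\Lambda\times_{\End_0X}\End_{\ge0}X$. It is a connective dg algebra with $H_0=\Lambda$, and it acts on $X$. Lift $d_b$ to a matrix $\tilde d_b$ over $\Lambda_X\otimes E$, and let $\tilde V\in\Perf(\Lambda_X\otimes B)$ be its cone. The matrix is invertible over $H_0(\Lambda_X\otimes R)=\Lambda\otimes S$, so $\tilde V\in\Perf\Lambda_X\otimes\cD$.

We claim that the image of $\tilde V$ in $\cC\otimes\Perf B$ is $L$. By \eqref{eq:adj}, the generators of $V_b$ define a morphism from the target of $X\otimes\tilde d_b$ to $L$, and its composite with $X\otimes\tilde d_b$ is null-homotopic. So this morphism extends over the cone. At the vertex $i$, the map $X\otimes\tilde d_b$ is split injective in $H_0\cC$ with cokernel $e_iL$. Thus the extension is an isomorphism at each vertex, which proves the claim.

Finally, $\phi_*\ch(\tilde V)$ lies in $HC^-_{4-2k}(\Lambda_X)$. By (C2) and \eqref{eq:conn}, this group maps isomorphically to $HC^-_{4-2k}(\Lambda)$. The image of the class is $\phi_*\ch(V_b)$, which is given by Proposition \ref{prop:modules}.
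\end{proof}

\subsection{Acyclic twisted complexes}
Extend the list of modules periodically by $V_{b+3}=V_b$.

\begin{lemma}\label{lem:kernel}
There are an integer $m\ge3$, a category $\cK$, functors $T_1,\ldots,T_m:\cK\to\Perf\Q$ and a class $v\in H^{(k)}_0(\cK)$ with the following properties.
\begin{enumerate}
\item The zero functor $\cK\to\Perf(\Lambda\otimes B)$ has a filtration with graded pieces $T_b\otimes V_b$, for $1\le b\le m$.
\item The number $(T_b)_*v\in H^{(k)}_0(\Q)=\Q$ is $1$ for $b=1$, and $0$ for $b\ge3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cB$ be the directed dg category with objects $1,2,\ldots$, in which $\hom(b,c)$ is $\hom(V_b,V_c)$ for $b>c$, is $\Q$ for $b=c$, and is zero otherwise. Let $\Psi:\Perf\cB\to\Perf\Lambda\otimes\cD$ be the functor sending $b$ to $V_b$, and let $\cK_\infty$ be its kernel. The identity of $V_b$ defines morphisms $\cdots\to b+6\to b+3\to b$, whose cones lie in $\cK_\infty$. For each $X\in\Perf\cB$, the map $\hom(b+3j,X)\to\hom(V_b,\Psi X)$ is a quasi-isomorphism for large $j$. So the pro-object $(b+3j)_j$ is left orthogonal to $\cK_\infty$, and it computes the morphisms out of $b$ in the quotient by $\cK_\infty$. It follows that
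$$\cK_\infty\to\Perf\cB\to\Perf\Lambda\otimes\cD$$
is a localization sequence. By Proposition \ref{prop:modules}(1), the class $\ch[1]-r\ch[2]\in H^{(k)}_0(\cB)$ lifts to $H^{(k)}_0(\cK_\infty)$.

Let $\cB_m\subset\cB$ be the full subcategory on $1,\ldots,m$. Since $H^{(k)}$ preserves filtered colimits, the lift comes from a class $v$ on $\cK=\cK_\infty\cap\Perf\cB_m$ for some $m\ge3$. The objects of $\cB_m$ form a full exceptional collection. So the identity functor of $\Perf\cB_m$ has a filtration with graded pieces $T_b\otimes b$, where $T_b(c)$ is $\Q$ for $b=c$ and zero otherwise. Restricting to $\cK$ and applying $\Psi$ gives (1). The map $H^{(k)}_0(\cB_m)\to H^{(k)}_0(\cB)$ is injective, so $v$ maps to $\ch[1]-r\ch[2]$ already on $\cB_m$. This gives (2).
\end{proof}

\section{Weinstein domains from foams}\label{s3}

We write $\cW(W)$ for the category of perfect modules over the wrapped Fukaya category. All the Floer theory we need is contained in the following results. As in \cite[\S1]{GPS1} and \cite[\S1]{Z}, we identify the standard models of $\cW$, $SC^*$ and the open-closed map $\mathcal{OC}$ used in these references.

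\begin{enumerate}
\item[(F1)] For a Weinstein domain $W^{2n}$ with $c_1=0$, the map $\mathcal{OC}:HH_*(\cW(W))\to SH^{n-*}(W)$ is an isomorphism \cite{CDGG,G1}, and it lifts to a morphism of $S^1$-complexes \cite[Theorem 1]{G2}.
\item[(F2)] On Weinstein sectors, $\cW$ takes products to tensor products and Weinstein sectorial coverings to homotopy colimits. The category of a Lefschetz fibration is generated by its thimbles \cite{GPS2}. For a compact manifold $Q$, possibly with boundary, $\cW(T^*Q)=\Perf\Q[Q]$ when gradings and orientations are defined by the cotangent polarization \cite[\S6]{GPS3}.
\item[(F3)] Let $\{X_\sigma\}$ be the Liouville sectors of a finite covering of a Liouville manifold $X$, together with their intersections. If $\mathcal{OC}$ is an isomorphism for every $X_\sigma$, then the unit lies in the image of the homology of $\colim_\sigma C(\cW(X_\sigma))$. This is the diagram in the proof of \cite[Theorem 1.2]{GPS1}. The hypothesis holds for cotangent bundles of balls and for the sectors of Lefschetz fibrations \cite[Examples 1.3 and 1.4]{GPS1}.
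\end{enumerate}

Multiplication by $u^k$ identifies $C\otimes\langle1,\ldots,u^{-k}\rangle$ with $C[u]/u^{k+1}$. Put $\eta=\mathcal{OC}^{-1}(1)\in HH_n(\cW(W))$. Then (F1) gives
\begin{equation}\label{eq:crit}
W\text{ admits a $k$-dilation}\iff u^k\eta=0\text{ in }H^{(k+1)}(\cW(W)).
\end{equation}

\subsection{Foams and flat connections}

\begin{definition}
A \emph{foam} consists of the following finite data.
\begin{enumerate}
\item Compact connected spin $4$-manifolds $Q_a$ with nonempty boundary, called \emph{facets}.
\item Closed connected spin $3$-manifolds $\Sigma_s$, called \emph{seams}, and integers $m_s\ge2$.
\item A spin diffeomorphism of $\bigsqcup_a\partial Q_a$ with the union, over all $s$, of $m_s$ ordered copies of $\Sigma_s$ and one copy of $-\Sigma_s$. These copies are the \emph{incoming sheets} and the \emph{outgoing sheet} of the seam.
\end{enumerate}
We denote by $Z$ the space obtained by identifying all sheets of each seam, and we require it to be connected.

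A \emph{flat connection} on $Z$ with values in $\cC$ consists of a $\cC$-valued local system on each facet and a $\Fil_{m_s}\cC$-valued local system on each seam. In addition, the graded pieces of the latter are identified with the restrictions to the incoming sheets, and its total object with the restriction to the outgoing sheet.
\end{definition}

Let $\Delta_m$ be the two-dimensional Liouville sector that thickens a star with $m+1$ legs; it is a disc with $m+1$ boundary punctures. Glue the sectors $T^*Q_a$ and $T^*\Sigma_s\times\Delta_{m_s}$ along collars $T^*\Sigma_s\times T^*[0,1]$, one for each sheet. This is a gluing of Weinstein pairs \cite{El}. Up to deformation, the result is the completion of an eight-dimensional Weinstein domain $W_Z$, which deformation retracts to $Z$.

\begin{proposition}\label{prop:universal}
We have $c_1(W_Z)=0$. For a suitable grading, $Z$ carries a flat connection with values in $\cW=\cW(W_Z)$, and every flat connection with values in a category $\cC$ is its image under a functor $\cW\to\cC$.
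\end{proposition}
\begin{proof}
Draw each star as an oriented train track, with the incoming legs merging tangentially into the outgoing leg. The bundles $TQ_a$ and $T\Sigma_s\oplus\R$ then glue to a spin vector bundle on $Z$ whose complexification is $TW_Z$. So $c_1=0$. We use this polarization to define gradings and orientations. It is spin, so the background class vanishes, and the signs are those of untwisted symplectic cohomology.

The category $\cW(\Delta_m)$ is the derived category of the linear quiver with $m$ vertices. In other words, it is freely generated by a filtered object of length $m$. The arcs transverse to the incoming legs are the graded pieces, and we number the legs accordingly. The arc transverse to the outgoing leg is the total object, by the surgery triangle of \cite{GPS2}. By (F2), $\cW$ is the colimit of the diagram formed by the spans
\begin{equation}\label{eq:span}
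\Perf\Q[Q_a]\longleftarrow\Perf\Q[\Sigma_s]\longrightarrow\Perf\Q[\Sigma_s]\otimes\cW(\Delta_{m_s}),
\end{equation}
one for each sheet. A functor out of this colimit is exactly a flat connection.
\end{proof}

\subsection{The unit}
By a \emph{system} $\cA$ we mean dg categories $\cA_a$ and $\cA_s$, together with a functor $\cA_s\to\cA_a$ for each sheet. Let $\Tot\cA$ be the colimit of the spans $C(\cA_a)\leftarrow C(\cA_s)\to C(\cA_s\otimes\cW(\Delta_{m_s}))$. We have $C(\cW(\Delta_m))\simeq\Q^m$, and the outgoing leg gives the sum of the basis vectors. Hence
$$\Tot\cA\simeq\Cone\Big(\bigoplus_sC(\cA_s)\to\bigoplus_aC(\cA_a)\Big),$$
where the map is the sum over the incoming sheets minus the outgoing sheet. The system $(\cW,\Fil_{m_s}\cW)$ has a tautological map $\Tot\to C(\cW)$. The universal flat connection maps the system $(\Q[Q_a],\Q[\Sigma_s])$ to it. Composing with assembly, we obtain a map of mixed complexes
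\begin{equation}\label{eq:assembly}
\Cone\Big(\bigoplus_sC_*(\Sigma_s)\to\bigoplus_aC_*(Q_a)\Big)\longrightarrow C(\cW),
\end{equation}
whose source has the trivial circle action.

The fourth homology of the source is the kernel of $\bigoplus_sH_3(\Sigma_s)\to\bigoplus_aH_3(Q_a)$. In a connected oriented manifold, the only relation among the classes of the boundary components is that their sum vanishes. As $Z$ is connected, the kernel is one-dimensional. It is spanned by the class $[Z]$ formed by the fundamental chains of all facets and seams. Let $\hat\eta\in HC^-_4(\cW)$ be the image of $[Z]$ under \eqref{eq:assembly}.

\begin{proposition}\label{prop:unit}
The class $\eta$ is a rational multiple of the image of $\hat\eta$ in $HH_4(\cW)$.
\end{proposition}
\begin{proof}
Choose a finite covering of $Z$ in which every nonempty intersection is either a ball in a facet, or the product of a ball in a seam with a star. Thicken it to a covering by sectors $X_\sigma$ of the form $T^*D^4$ or $T^*D^3\times\Delta_m$. The second is the sector of the Lefschetz fibration given by a Morsification of $z_0^{m+1}+z_1^2+z_2^2+z_3^2$; compare \cite{Sh}. So (F3) applies, and $\eta$ comes from $H_4(\colim_\sigma C(\cW(X_\sigma)))$.

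Each $C(\cW(X_\sigma))$ has homology only in degree zero, where it is $\Q$ or $\Q^m$. Take the colimit first over the balls in a single facet or seam. This gives the assembly maps of the three terms of \eqref{eq:span}, because the equivalence $\cW(T^*Q)=\Perf\Q[Q]$ is itself descent for a covering by balls. Hence the map $\colim_\sigma C(\cW(X_\sigma))\to C(\cW)$ is \eqref{eq:assembly}, and the fourth homology of its source is spanned by $[Z]$.
\end{proof}

Let $L_a\in\cW$ be a stalk of the universal flat connection on $Q_a$, and let $h_a:\Q[\pi_1Q_a]\to\End_0(L_a)$ be its holonomy. Here and below, the brackets around a discrete group denote its group algebra.

\begin{proposition}\label{prop:formula}
Suppose that each seam $\Sigma_s$ bounds a compact connected oriented manifold $U_s$, that $\pi_1\Sigma_s\to\pi_1U_s$ is onto, and that along every sheet its kernel maps trivially to the fundamental group of the facet. Let $\hat Q_a$ be the closed oriented manifold obtained by capping off $Q_a$ with copies of the $U_s$, so that $\pi_1\hat Q_a=\pi_1Q_a$. Then
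$$u^2\hat\eta=\sum_a(h_a)_!\big(u^2[\hat Q_a]\big)\quad\text{in }HC^-_0(\cW),$$
where $[\hat Q_a]\in H_4(\pi_1Q_a;\Q)$ is mapped to $HP_4(\Q[\pi_1Q_a])$ by assembly.
\end{proposition}
\begin{proof}
Let $\cA_a$ be the connective cover of the full subcategory of $\cW$ on the objects isomorphic to $L_a$. Define $\cA_s$ in the same way from a stalk in $\Fil_{m_s}\cW$. Then \eqref{eq:assembly} factors through the connective mixed complex $\Tot\cA$. By \eqref{eq:conn}, it suffices to prove the identity in $HP_0(\Tot\cA)$.

Put $\bar\cA_a=H_0\cA_a$, and let $\bar\cA_s$ be the quotient of $H_0\cA_s$ by the morphisms that vanish on all sheets. By Lemma \ref{lem:nil} and (C2), the map $\Tot\cA\to\Tot\bar\cA$ is an isomorphism on $HP$.

A local system with values in the ordinary category $\bar\cA_s$ is determined by its holonomy. By the hypothesis, the one on $\Sigma_s$ extends over $U_s$. Applying the functors of the sheets, we extend the $\bar\cA_a$-valued local system on $Q_a$ over $\hat Q_a$. Thus the map from the source of \eqref{eq:assembly} to $\Tot\bar\cA$ factors through
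$$\Cone\Big(\bigoplus_sC_*(U_s)\to\bigoplus_aC_*(\hat Q_a)\Big).$$
In this complex, the fundamental chains of the $U_s$ give a homology between $[Z]$ and $\sum_a[\hat Q_a]$.
\end{proof}

\section{Ring relations from groups}\label{s4}

\subsection{Three-manifold groups}
We shall need a local system on a seam to induce an action of the algebra $B$ of \S\ref{ss:modules}. Fundamental groups of $3$-manifolds are very restricted, but by Lemma \ref{lem:nil} it is enough to control them modulo a power of an ideal. Put
$$\Theta=\{\pm e_0\pm e_1\pm e_2\}\cong(\Z/2)^3,\qquad G=(1+\rad B)\rtimes\Theta\subset B^\times .$$

\begin{proposition}\label{prop:3mfd}
For every $m\ge1$ there are a closed connected oriented $3$-manifold $Y$ and a homomorphism $\rho:\pi=\pi_1Y\to G$ with the following property. Let $\Q[\pi]\to\Q\times B$ be given by the augmentation and $\rho$, and let $I$ be its kernel. Then $\Q[\pi]/I^m\to\Q\times B$ has a section which is an algebra homomorphism.
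\end{proposition}
\begin{proof}
Let $\chi_0,\chi_1,\chi_2$ be the coordinate characters of $\Theta$. Write $E_{10}=e_1Be_0$ and $E_{21}=e_2Be_1$, and let $\cR_B\subset E_{21}\otimes E_{10}$ be the space of relations of $B$. Put
$$\fv=E_{10}\oplus E_{21}\oplus\cR_B^*,$$
and let $\Theta$ act on the three summands by $\chi_0\chi_1$, $\chi_1\chi_2$ and $\chi_0\chi_2$. The inclusion of $\cR_B$ is an element $\mu$ of $\cR_B^*\otimes E_{21}\otimes E_{10}\subset\bigwedge^3\fv$, and $\mu$ is $\Theta$-invariant.

Let $\fg$ be the graded Lie algebra generated by $\fv$, with the contractions $\iota_\alpha\mu\in\bigwedge^2\fv$, for $\alpha\in\fv^*$, as relations. Let $\fn$ and $\cU$ be the quotients of $\fg$ and of its enveloping algebra by their parts of degree at least $3m$. Let $\Gamma=\exp(\fn)\rtimes\Theta$, a discrete group. Sending $\cR_B^*$ to zero defines an algebra map $\cU\rtimes\Theta\to B$, and hence a homomorphism $\Gamma\to G$.

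\textbf{Step 1: a first manifold.} The Chevalley--Eilenberg boundary of $\mu$ is, up to sign, $\sum_jv_j\wedge[\iota_{v_j^*}\mu]$, where $v_j$ runs through a basis of $\fv$ and $[\,\cdot\,]:\bigwedge^2\fv\to\fn$ is the bracket. This is zero. So $\mu$ defines a class in $H_3(\fn)^\Theta$, which is $H_3(\Gamma;\Q)$ by Nomizu's theorem \cite{No}, applied to the lattices exhausting $\exp(\fn)$. Represent a positive multiple of this class by a map $Y\to B\Gamma$, with $Y$ closed, connected and oriented. After connected sums with copies of $S^1\times S^2$, the image of $\pi=\pi_1Y$ contains $\Theta$ and the exponentials of a basis of $\fv$.

Let $\tilde Y$ be the induced $\Theta$-cover, with fundamental group $\tilde\pi$. The image of $\tilde\pi$ is a lattice in $\exp(\fn)$, and the first rational homology of this lattice is $\fv$. Therefore $H_1(\tilde Y;\Q)\to\fv$ is onto, and its kernel is spanned by elements of $\ker(\pi\to\Gamma)$.

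\textbf{Step 2: surgery.} Suppose that this kernel is nonzero. Choose a knot $\kappa\subset Y$ that is trivial in $\Gamma$ and whose lifts are nonzero in $H_1(\tilde Y;\Q)=\bigoplus_\chi H_1(Y;\Q_\chi)$. Let $Y'$ be its exterior. Each character $\chi$ of $\Theta$ is self-dual and trivial on $\partial Y'$. By duality, the kernel of $\Q^2=H_1(\partial Y';\Q_\chi)\to H_1(Y';\Q_\chi)$ is a line.

Perform an integral surgery on $\kappa$ whose slope lies on none of these finitely many lines. For every $\chi$, the first homology of the new manifold with coefficients in $\Q_\chi$ is
$$\coker\big(H_1(\partial Y';\Q_\chi)\to H_1(Y';\Q_\chi)\big)=H_1(Y;\Q_\chi)/\langle\kappa\rangle .$$
So the first Betti number of $\tilde Y$ drops. The map to $B\Gamma$ extends over the trace of the surgery, and neither the class in $H_3(\Gamma;\Q)$ nor the image of $\pi$ changes. After finitely many such surgeries, $H_1(\tilde Y;\Q)=\fv$. Let $\rho$ be the composite $\pi\to\Gamma\to G$.

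\textbf{Step 3: the truncated group algebra.} The image of $[\tilde Y]$ in $\bigwedge^3\fv$ is a nonzero multiple of $\mu$. By Poincar\'e duality, the image of $H_2(\tilde Y;\Q)\to\bigwedge^2\fv$ consists of the $\iota_\alpha\mu$. Let $\fa\subset\Q[\tilde\pi]$ be the augmentation ideal. The graded algebra $\bigoplus_j\fa^j/\fa^{j+1}$ is generated by $\fv$, and the image of $H_2$ vanishes in $\fa^2/\fa^3$ \cite{Su}. So it is a quotient of the enveloping algebra of $\fg$, and $\dim\Q[\tilde\pi]/\fa^{3m}\le\dim\cU$. The map $\Q[\tilde\pi]/\fa^{3m}\to\cU$ is onto, because it is onto $\fv$ in degree one. It is therefore an isomorphism. Decomposing by the cosets of $\tilde\pi$, we get
$$\Q[\pi]/\fa^{3m}\Q[\pi]\cong\cU\rtimes\Theta .$$
Since $(\rad B)^3=0$, we have $\fa^3\subset I$. So $\Q[\pi]/I^m$ is a quotient of $\cU\rtimes\Theta$.

\textbf{Step 4: the section.} Let $\epsilon_\chi\in\Q[\Theta]$ be the idempotent of the character $\chi$. If $\chi\notin\{1,\chi_0,\chi_1,\chi_2\}$, then $\epsilon_\chi$ maps to zero in $\Q\times B$. Being idempotent, it is then zero in $\Q[\pi]/I^m$. Send $(1,0)$ to the idempotent of the trivial character, and put
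$$e_i\mapsto\epsilon_{\chi_i},\qquad x\mapsto x\epsilon_{\chi_0}\quad(x\in E_{10}),\qquad x'\mapsto x'\epsilon_{\chi_1}\quad(x'\in E_{21}).$$
If $\sum x'\otimes x\in\cR_B$, then $\sum[x',x]=0$ in $\fg$, and so
$$\sum x'x\,\epsilon_{\chi_0}=\sum xx'\epsilon_{\chi_0}=\sum x\,\epsilon_{\chi_0\chi_1\chi_2}\,x'=0 .$$
Hence the assignment is an algebra homomorphism, and it is a section by construction.
\end{proof}

\subsection{Elementary matrices}
Let $\EL_N(\Lambda)$ be the group generated by the elementary matrices $e_{ij}(a)$. Call a pair $(g,h)$ of its elements \emph{null} if $(g-1)(h-1)=0$ in $\Mat_N(\Lambda)$. Relations of this form are the ones that a seam will be able to impose.

\begin{lemma}\label{lem:matrix}
Let $N\ge3$, and let $\sigma:\Gamma_0\to\EL_N(\Lambda)$ be a homomorphism from a finitely presented group. Then $\sigma$ factors through a finitely presented group $\Gamma$ that contains finitely many pairs $(g_j,h_j)$, mapping to null pairs, with the following property. The map
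$$\Q[\Gamma]\big/\big((g_j-1)(h_j-1)\big)\longrightarrow\Q\times\Mat_N(\Lambda)$$
has an algebra section that sends $(1,\sigma(g))$ to the class of $g$ for every $g\in\Gamma_0$.
\end{lemma}
\begin{proof}
Let $A$ be the quotient of $\Q[\EL_N(\Lambda)]$ by the elements $(g-1)(h-1)$, for all null pairs. We first show that $A\cong\Q\times\Mat_N(\Lambda)$. For $i\ne j$ put $x_{ij}(a)=e_{ij}(a)-1\in A$. Then $x_{ij}(a)x_{pq}(b)=0$ whenever $j\ne p$. For distinct $i,j,l$, the relations
$$e_{ij}(a)e_{ij}(b)=e_{ij}(a+b),\qquad e_{ij}(a)e_{jl}(b)=e_{il}(ab)e_{jl}(b)e_{ij}(a)$$
now say that $x_{ij}$ is additive and that $x_{ij}(a)x_{jl}(b)=x_{il}(ab)$. Consequently
$$x_{ij}(a)x_{ji}(b)=x_{ij}(a)x_{jl}(b)x_{li}(1)=x_{il}(ab)x_{li}(1).$$
So $x_{ii}(a):=x_{ij}(a)x_{ji}(1)$ does not depend on $j$. Expanding each diagonal factor by means of a third index, we find that $x_{ij}(a)x_{pq}(b)=\delta_{jp}x_{iq}(ab)$ for all indices. Thus the $x_{ij}$ define a non-unital homomorphism $\Mat_N(\Lambda)\to A$, that is, a unital one $\Q\times\Mat_N(\Lambda)\to A$. It is a section of the obvious map, and it is onto because its image contains every $e_{ij}(a)$. Hence it is an isomorphism.

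The algebra $A$ is the filtered colimit of the algebras in the statement, taken over all choices of $\Gamma$ and of the pairs. The algebra $\Q\times\Mat_N(\Lambda)$ is finitely presented, so the isomorphism lifts to one of them. Since $\Gamma_0$ is finitely generated, the last condition holds at some later stage.
\end{proof}

\section{Examples and applications}\label{s5}

\subsection{The foam}\label{ss:foam}
Recall that $k\ge4$ is fixed. Take $m$ from Lemma \ref{lem:kernel}, and then $Y$, $\pi$ and $\rho$ from Proposition \ref{prop:3mfd}. Let $Y^\circ$ be the complement of an open ball in $Y$, and give it a spin structure. Put $Q=Y^\circ\times[0,1]$ and $\Sigma=\partial Q$. The inclusions $Y^\circ\times\{0\}\subset\Sigma\subset Q$ induce maps $\pi\to\pi_1\Sigma\to\pi$ whose composite is the identity.

For $1\le b\le m$, identify $V_b$ with $\Lambda^{N_b}$ by choosing bases of the $e_iV_b$. Then $1+\rad B$ acts by unitriangular matrices, and $\Theta$ acts by diagonal matrices of signs with determinant $1$. So $\rho$ gives a homomorphism $\pi\to\EL_{N_b}(\Lambda)$, and $N_b\ge4$.

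Call $b$ \emph{special} if $b\equiv1\pmod 3$. For special $b$ we also map $\Z^4$ to $\EL_{N_b}(\Lambda)$ by
\begin{equation}\label{eq:diag}
x_i\mapsto\operatorname{diag}(x_i,x_i^{-1},1,\ldots,1).
\end{equation}
Apply Lemma \ref{lem:matrix} with $\Gamma_0=\pi*\Z^4$ if $b$ is special, and with $\Gamma_0=\pi$ otherwise. We get a group $\Gamma_b$ and finitely many pairs in it.

The foam $Z$ is built in three steps. All surgeries take place in the interior and preserve spin structures.

\textbf{Step 1: the pages.} Start from $Q\#\T^4$ if $b$ is special, and from $Q$ otherwise. By connected sums with $S^1\times S^3$ and surgeries on circles, change the fundamental group from $\Gamma_0$ to $\Gamma_b$. Call the result $Q_b$. Let $Q_0$ be a simply connected manifold obtained from $-Q$ by surgeries on circles. Make $\Sigma$ a seam with incoming sheets $\partial Q_1,\ldots,\partial Q_m$ and outgoing sheet $\partial Q_0$.

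\textbf{Step 2: the relations.} For each of the chosen pairs $(g,h)$ in $\Gamma_b$, embed in the interior of $Q_b$ a wedge of two circles that represents the pair up to simultaneous conjugation. Choose these wedges disjoint. Let $U$ be a regular neighborhood of one of them. Let $U_g$ and $U_h$ be obtained from $U$ by surgery on a circle representing $g$ and $h$, respectively. Remove the interior of $U$ from $Q_b$. Make $\partial U$ a seam with incoming sheets $\partial U_g$ and $\partial U_h$, in this order, and with outgoing sheet the new boundary component of $Q_b$.

\textbf{Step 3: the top cohomology.} Remove three open balls from each facet constructed so far. Make the three boundary spheres the two incoming sheets and the outgoing sheet of a seam $S^3$.

The removals in Steps 2 and 3 do not change fundamental groups, and we keep the names of the facets. The group $H^4(Z;\Z)$ has one generator for each facet and one relation for each seam. The seams of Step 3 say that each generator equals twice itself. Hence
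\begin{equation}\label{eq:H4}
H^4(Z;\Z)=0 .
\end{equation}

Let $\cW=\cW(W_Z)$. Let $F\in\Fil_m\cW$ be the stalk of the universal flat connection at a base point of $Y^\circ\times\{0\}$. Then $L_b=\gr_bF$ is a stalk on $Q_b$. A seam of Step 2 gives an exact triangle $L'\to L_b\to L''$ on which $g$ and $h$ act, with $g$ trivial on $L'$ and $h$ trivial on $L''$. So $h-1$ factors through $L'$, and $g-1$ vanishes on $L'$. It follows that $(g-1)(h-1)=0$ in $\End_0(L_b)$. Lemma \ref{lem:matrix} now provides a homomorphism
\begin{equation}\label{eq:action}
\Q\times\Mat_{N_b}(\Lambda)\to\End_0(L_b)
\end{equation}
through which the holonomy of $\Gamma_0$ factors. Let $X_b\in\cW$ be the image of the first diagonal matrix unit, and let $f_b:\Lambda\to\End_0(X_b)$ be the induced action.

\begin{lemma}\label{lem:eta}
We have $u^2\hat\eta=2\sum_{b\ \mathrm{special}}(f_b)_!(u^2\omega)$.
\end{lemma}
\begin{proof}
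Apply Proposition \ref{prop:formula}, filling the three kinds of seams by $Q$, $U$ and $D^4$. Its hypothesis holds for $\Sigma$ because each map $\pi_1\Sigma\to\pi_1Q_b$ factors through $\pi_1Q$. For the other seams the kernel in question is trivial.

The facets $Q_0$, $U_g$ and $U_h$ have trivial or infinite cyclic fundamental group, so they contribute nothing. For $b\ge1$, the manifold $\hat Q_b$ is bordant over $B\Gamma_b$ to the double of $Q$, together with a copy of $\T^4$ if $b$ is special. The double bounds $Q\times[0,1]$ over $B\pi$. So only the tori contribute.

By \eqref{eq:diag}, for special $b$ the object $L_b$ is the sum of two copies of $X_b$, on which $x_i$ acts by $f_b(x_i)$ and by $f_b(x_i)^{-1}$, and of a summand with trivial action of $\Z^4$. The last summand contributes zero. The first two contribute $(f_b)_!(u^2\omega)$ each, because inversion preserves $[\T^4]$.
\end{proof}

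\subsection{The order of dilation}

\begin{proposition}\label{prop:upper}
We have $u^k\hat\eta=0$ in $HC^-(\cW)$.
\end{proposition}
\begin{proof}
The group $\pi$ acts on $F$ through $\pi\to\pi_1\Sigma$. On $L_b$, the action of $\Q[\pi]$ is the composite of
$$\Q[\pi]\to\Q\times B\to\Q\times\Mat_{N_b}(\Lambda)$$
with \eqref{eq:action}. So $I$ acts by zero on every graded piece, and $I^m$ acts by zero on $F$ by Lemma \ref{lem:nil}. The section of Proposition \ref{prop:3mfd} gives a homomorphism $\Q\times B\to\End_0(F)$. Thus the summands $e_iF$ form a representation of $B$ in the homotopy category of $\Fil_m\cW$. By Lemma \ref{lem:rigid}(1), it lifts to an object $\tilde F$ of
$$(\Fil_m\cW)\otimes\Perf B=\Fil_m(\cW\otimes\Perf B).$$

The graded piece $\gr_b\tilde F$ lifts $X_b\otimes_\Lambda V_b$, so it lies in $\cW\otimes\cD$ by Lemma \ref{lem:rigid}(2). As $Q_0$ is simply connected, $\Q[\pi]$ acts on the total object of $F$ through the augmentation. So the $e_i$ act on it by zero, and the total object of $\tilde F$ vanishes. Since $\cW\otimes\cD$ is a full triangulated subcategory of $\cW\otimes\Perf B$, we obtain
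$$\sum_{b=1}^m[\gr_b\tilde F]=0\quad\text{in }K_0(\cW\otimes\cD).$$
Apply $\phi_*\circ\ch$. By Lemma \ref{lem:rigid}(2), this gives $u^{k-2}\sum_{b\ \mathrm{special}}(f_b)_!(u^2\omega)=0$. The claim now follows from Lemma \ref{lem:eta}.
\end{proof}

\begin{proposition}\label{prop:lower}
We have $u^{k-1}\hat\eta\neq0$ in $H^{(k)}(\cW)$.
\end{proposition}
\begin{proof}
Let $\cK$, $T_b$ and $v$ be as in Lemma \ref{lem:kernel}, and put $\cT=\Fun(\cK,\Perf\Lambda)$. We construct a flat connection on $Z$ with values in $\cT$, following the three steps of \S\ref{ss:foam}.

Lemma \ref{lem:kernel}(1) provides an object of $\Fil_m\cT$ with a coherent action of $B$. Its total object is zero, and its graded pieces are the $T_b\otimes V_b$. Through $\pi_1\Sigma\to\pi\to G$, it defines a local system on $\Sigma$. On $Q_0$ take the zero local system. On $Q_b$ take $T_b\otimes\Lambda^{N_b}$, with $\Gamma_b$ acting through $\EL_{N_b}(\Lambda)$.

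Consider next a seam of Step 2. The pair $(g,h)$ is null, so the submodule $J=\ker(g-1)\subset\Lambda^{N_b}$ contains the image of $h-1$. Hence $J$ is invariant under $g$ and $h$, with $g$ trivial on $J$ and $h$ trivial on $\Lambda^{N_b}/J$. Both modules are perfect, because $\Lambda$ is regular and noetherian. Put $T_b\otimes J$ on $U_g$, put $T_b\otimes(\Lambda^{N_b}/J)$ on $U_h$, and put the corresponding filtered object on $\partial U$.

This is a flat connection on the foam as it stands after Step 2. The constant local systems with the same stalks form a second flat connection. Take the direct sum of the first with the shift by $[1]$ of the second. Every stalk on a facet then has the form $X\oplus X[1]$. The sum of the three triangles
$$X[1]\to X[1]\to0,\qquad 0\to X\to X,\qquad X\to0\to X[1]$$
is an exact triangle whose three terms are all $X\oplus X[1]$. Put it, as a constant local system, on the corresponding seam of Step 3.

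By Proposition \ref{prop:universal}, we obtain a functor $\Phi:\cW\to\cT$. The object $\Phi(L_b)$ is the sum of $T_b\otimes\Lambda^{N_b}$ and of a summand with trivial holonomy. The map \eqref{eq:action} was defined by a section, so $\Phi(X_b)=T_b\otimes\Lambda$, with its standard action of $\Lambda$. This action comes from the dg functor $\iota_b=T_b\otimes(-):\Perf\Lambda\to\cT$. Lemma \ref{lem:eta} therefore gives
$$u^2\,\Phi_*\hat\eta=2u^2\sum_{b\ \mathrm{special}}(\iota_b)_*\omega .$$

Take the product with $v$, and then apply the evaluation functor $\cT\otimes\cK\to\Perf\Lambda$. This defines a $\Q[u]$-linear map $\lambda:H^{(k)}(\cT)\to H^{(k)}(\Lambda)$ with $\lambda((\iota_b)_*\omega)=\omega\cdot(T_b)_*v$. By Lemma \ref{lem:kernel}(2), we get $\lambda(u^2\Phi_*\hat\eta)=2u^2\omega$. Multiplying by $u^{k-3}$ gives $\lambda(u^{k-1}\Phi_*\hat\eta)=2u^{k-1}\omega$, which is nonzero by \eqref{eq:omega}.
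\end{proof}

\begin{theorem}\label{thm:main}
For every $k\ge4$, the eight-dimensional Weinstein domain $W_Z$ satisfies $\rD(W_Z)=k$ and $H^4(W_Z;\Z)=0$, and its complex tangent bundle is trivial.
\end{theorem}
\begin{proof}
For every $j$, the class $u^j\hat\eta\in H^{(j+1)}(\cW)$ depends only on the image of $\hat\eta$ in $HH_4(\cW)$. By Proposition \ref{prop:lower}, this image is nonzero. So $SH^*(W_Z)\neq0$ by (F1), and hence $\eta\ne0$. The multiple in Proposition \ref{prop:unit} is therefore nonzero. Now \eqref{eq:crit} and Propositions \ref{prop:upper} and \ref{prop:lower} show that $W_Z$ admits a $k$-dilation and no $(k-1)$-dilation.

The second claim is \eqref{eq:H4}. Finally, $W_Z$ has the homotopy type of a $4$-complex and $c_1=c_2=0$, so its complex tangent bundle is trivial.
\end{proof}

\subsection{Weinstein balls}

\begin{lemma}\label{lem:ball}
Let $W$ be a Weinstein domain of dimension $2n\ge6$ with trivial complex tangent bundle and $H^n(W;\Z)=0$. Then $W$ becomes diffeomorphic to a ball after a flexible Weinstein cobordism is attached.
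\end{lemma}
\begin{proof}
For $j=1,\ldots,n-1$ in turn, we attach smooth $(j+1)$-handles to kill $\pi_j$. At each stage the manifold has handles of index at most $n$ only, so $\pi_j$ of its boundary surjects onto its own $\pi_j$. As usual in framed surgery, the attaching spheres can be embedded and framed so that the stable framing extends.

Handles of index less than $n$ do not change $H^n$. Before the last step we therefore have $H_n=0$, and $\pi_{n-1}=H_{n-1}$ is free. We attach the $n$-handles along a basis. The result is contractible with simply connected boundary, so it is a ball by the $h$-cobordism theorem.

The map $SO(2n)/U(n)\to SO/U$ is $(2n-1)$-connected, so the stable framing extends the almost complex structure of $W$ over the new handles. A cobordism of dimension at least $6$ with an almost complex structure and with handles of index at most $n$ carries a flexible Weinstein structure that extends the given one near its negative end \cite[Theorem 13.1]{CE}.
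\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For $k\le3$ take the Milnor fiber of $x_0^{k+1}+\cdots+x_n^{k+1}$ and apply \cite[Theorem 5.4]{Z}.

Let $k\ge4$. The order of dilation of a product is the minimum of the orders of the factors \cite[Proposition 3.30]{Z}, and the cotangent bundle of a torus has infinite order \cite[Example 3.10]{Z}. By Theorem \ref{thm:main}, the domain $W_Z\times D^*\T^{n-4}$ therefore has $\rD=k$, and it satisfies the hypotheses of Lemma \ref{lem:ball}. Attaching a flexible cobordism does not change $\rD$ \cite[Proposition 3.32]{Z}. So we obtain a Weinstein domain $\BB_k$, diffeomorphic to the $2n$-ball, with $\rD(\BB_k)=k$.

The equivariant complex of $\BB_k$ is $\Z$-graded, and the only classes of constant loops in degree zero are the multiples of $1$. Hence a $j$-semi-dilation on $\BB_k$ gives a $j$-dilation, and $\rSD(\BB_k)=k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
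Let $W_{\mathrm{flex}}$ be a flexible Weinstein domain almost symplectomorphic to the given one \cite[Theorem 13.1]{CE}. The boundary connected sum $W'=W_{\mathrm{flex}}\natural\,\BB_k$ has the same almost symplectic type. It is obtained from $\BB_k$ by attaching a flexible cobordism, so $\rD(W')=k$. By monotonicity \cite[Proposition 3.9]{Z}, we have $k=\rSD(\BB_k)\le\rSD(W')\le\rD(W')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Put $W_k=\BB_4\natural\cdots\natural\,\BB_k$. The Viterbo transfer to the disjoint union of the summands is a morphism of $S^1$-complexes that sends $1$ to $(1,\ldots,1)$. It is a quasi-isomorphism by \cite{Ci}. So $\rD(W_k)$ is the largest of the orders of the summands, which is $k$. As $W_k$ is a ball, $\rSD(W_k)=\rD(W_k)$. The last assertion follows from monotonicity.
\end{proof}

\end{document}
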